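\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\allowdisplaybreaks
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Hs}{\mathcal H^s}
\newcommand{\K}{\mathcal K}
\newcommand{\LL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\erf}{erf}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Sharp interface limits for a fractional heat operator]{Sharp interface limits and partial regularity\\ for a fractional heat operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Allen--Cahn equation converges to a weak mean curvature flow, which is smooth almost everywhere provided that it has unit density. In this note we consider the equation $(\partial_t-\Delta)^su+\eps^{-2s}F'(u)=0$ in $\R^{n+1}$, for $0<s<1/2$, and we prove an unconditional result. In every dimension, solutions of bounded energy subconverge, without loss of energy, to a nonlocal mean curvature flow with memory. The limit interface is a $C^\infty$ moving hypersurface outside a closed set of parabolic Hausdorff dimension at most $n$, and this bound is sharp. No density, stability or genericity hypothesis is needed. As $s\to1/2$ the interfaces accumulate on the classical level set flow.

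\medskip\noindent
2020 {\em Mathematics Subject Classification.} 35R11, 35K65, 35B25, 53E10.
\end{abstract}
\maketitle

\section{Introduction}

Fractional powers of the heat operator $\mathcal H=\partial_t-\Delta$ are Dirichlet to Neumann maps of local, degenerate parabolic equations. This was shown by Nystr\"om and Sande \cite{NS} and by Stinga and Torrea \cite{ST}. The motivation in \cite{NS} was to obtain a parabolic setting in which the extension of Caffarelli and Silvestre \cite{CSi} can be used, since no such tool is at hand for $\partial_t+(-\Delta)^s$. One of the main achievements of the elliptic extension is the regularity theory of nonlocal minimal surfaces \cite{CRS}, where it supplies the monotonicity formula. The usual evolution of these surfaces is the fractional mean curvature flow, which is the sharp interface limit associated with $\partial_t+(-\Delta)^s$, see \cite{Im}, \cite{IS}, \cite{HP}. Here the missing tool is felt: the survey \cite{Di} asks for a nonlocal version of Huisken's monotonicity formula \cite{Hu}, or a replacement, as a way to understand singularities.

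In this note we develop the theory of moving interfaces for $\Hs$. The outcome is a partial regularity theorem which is stronger than the one known for $\mathcal H$ itself.

Throughout, $0<s<1/2$ and $a=1-2s$. Points of $\R^{n+1}$ are written $z=(x,t)$ or $\zeta=(\xi,\tau)$. Let $W(\xi,\tau)=(4\pi\tau)^{-n/2}e^{-|\xi|^2/(4\tau)}$, and let $K(\zeta)=\tau^{-1-s}W(\xi,\tau)$ for $\tau>0$ and $K(\zeta)=0$ otherwise. Then
\[
\Hs u(z)=\frac1{|\Gamma(-s)|}\int\bigl(u(z)-u(z-\zeta)\bigr)K(\zeta)\,d\zeta .
\]
Fix $F\in C^\infty(\R)$ with $F(\pm1)=F'(\pm1)=0$, $F''(\pm1)>0$ and $F>0$ on $(-1,1)$. We study the Allen--Cahn equation
\begin{equation}\label{AC}
\Hs u+\eps^{-2s}F'(u)=0\quad\text{in }\R^n\times I,
\end{equation}
where $I$ is an open interval. A solution is a measurable function $u:\R^{n+1}\to[-1,1]$ which is smooth in $\R^n\times I$ and satisfies \eqref{AC} there. With $X=(x,y)$, $y>0$, the extension of a bounded function $u$ is
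\begin{equation}\label{ext}
U(X,t)=\gamma_sy^{2s}\int u(z-\zeta)e^{-y^2/(4\tau)}K(\zeta)\,d\zeta,\qquad \gamma_s=\frac1{4^s\Gamma(s)}.
\end{equation}
Put $\nabla=(\nabla_x,\partial_y)$ and $\LL_b=\partial_t-\Delta_x-\partial_y^2-by^{-1}\partial_y$. By \cite{NS}, \cite{ST}, equation \eqref{AC} turns into
\begin{equation}\label{ACext}
\LL_aU=0\ \text{ for }y>0,\qquad \lim_{y\to0}y^a\partial_yU=\kappa\eps^{-2s}F'(u),
\end{equation}
where $\kappa=2^{a}\Gamma(1-s)/\Gamma(s)$. The energy at time $t$ is the measure
\[
\mu_t=\tfrac12y^a|\nabla U|^2\,dX+\kappa\eps^{-2s}F(u)\,dx\,\delta_0(dy).
\]

We next describe the limit problem. Given a measurable $u:\R^{n+1}\to[-1,1]$, let $E^\pm$ be the open set of points near which $u=\pm1$ a.e., and let $\Sigma=\R^{n+1}\setminus(E^+\cup E^-)$ be the interface. The law of motion is
\begin{equation}\label{flow}
\K[u](z):=\lim_{\delta\to0}\int_{\tau>\delta}u(z-\zeta)K(\zeta)\,d\zeta=0\qquad\text{for }z\in\Sigma .
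\end{equation}
Thus the two phases balance each other in the past of every point of the interface. For sets independent of $t$ this is the nonlocal minimal surface equation. If $u=\sgn d$, where $d(\cdot,t)$ is the signed distance to a smooth moving hypersurface, then $(1-2s)\K[u]\to2\pi^{-1/2}(\Delta d-\partial_td)$ on $\Sigma$ as $s\to1/2$, see \eqref{taylor}. So \eqref{flow} is a mean curvature flow with memory.

For $z_0=(x_0,t_0)$ we use the backward cylinders
\[
C_r^-(z_0)=B(x_0,r)\times(t_0-r^2,t_0],\qquad Q_r^-(z_0)=\{(x,y,t):(x,t)\in C_r^-(z_0),\ 0<y<r\},
\]
and we omit $z_0$ when it is the origin. We call $u$ a \emph{viscosity solution} of \eqref{flow} in an open set $O$ if the following holds for both signs. Let $z_0\in\Sigma\cap O$ and let $\varphi$ be smooth, with $\varphi(z_0)=0$ and $\nabla_x\varphi(z_0)\ne0$. If $u=\pm1$ a.e.\ in $\{\varphi>0\}\cap C_r^-(z_0)$ for some $r>0$, then $\pm\K[u](z_0)\le0$. In this situation $\pm\K[u](z_0)$ always exists in $(-\infty,\infty]$.

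The first theorem identifies the limit of \eqref{AC}.

\begin{theorem}\label{T1}
Let $u_k$ solve \eqref{AC} with $\eps=\eps_k\to0$. Assume, for every compact $J\subset I$, that
\begin{equation}\label{energy}
\sup_k\sup_{x\in\R^n}\int_J\mu_t^k\bigl(B(x,1)\times[0,1]\bigr)\,dt<\infty .
\end{equation}
Then a subsequence converges weakly$^*$ in $L^\infty(\R^{n+1})$ to a function $u$, and the following holds for times in $I$.
\begin{enumerate}
\item[(i)] $\Sigma=\partial E^+=\partial E^-$ has measure zero, and $u_k\to\pm1$ locally uniformly in $E^\pm$. In particular the level sets $\{u_k=\lambda\}$, $|\lambda|<1$, converge locally to $\Sigma$.
\item[(ii)] $\nabla U_k\to\nabla U$ in $L^2_{\rm loc}(\{y\ge0\},y^adXdt)$, and $\eps_k^{-2s}F(u_k)\to0$ in $L^1_{\rm loc}$.
\item[(iii)] $u$ is a viscosity solution of \eqref{flow}.
\end{enumerate}
\end{theorem}

The second theorem is local, and it involves no energy. We write $x=(x',x_n)$.

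\begin{theorem}\label{T2}
There is $\sigma_0=\sigma_0(n,s)>0$ with the following property. Let $u$ be a viscosity solution of \eqref{flow} in $B(0,1)\times(-1,0)$, and assume that $u=\pm1$ a.e.\ in the part of this cylinder where $\pm x_n>\sigma_0$. Then in $B(0,1/2)\times(-1/4,0)$ we have
\begin{equation}\label{graph}
E^\pm=\{\pm(x_n-\psi(x',t))>0\}\quad\text{with }\psi\in C^\infty,
\end{equation}
and $\K[u]=0$ at every point of $\Sigma$.
\end{theorem}

A point of $\Sigma$ is \emph{regular} if \eqref{graph} holds near it after a rotation in $x$, and \emph{singular} otherwise. Parabolic Hausdorff dimension refers to the metric $|x-\tilde x|+|t-\tilde t|^{1/2}$, so that a smooth moving hypersurface has dimension $n+1$. We can now state the main result.

\begin{theorem}\label{T3}
Let $u$ be any limit as in Theorem \ref{T1}. The singular points of $\Sigma$ form a relatively closed subset of $\R^n\times I$ of parabolic Hausdorff dimension at most $n$. At all other points of $\Sigma$ in $\R^n\times I$, equation \eqref{flow} holds classically.
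\end{theorem}

In particular, at almost every time the interface is smooth outside a set of dimension at most $n-2$. The last theorem shows that these results apply to the initial value problem, that the bound $n$ cannot be lowered, and that classical mean curvature flow is recovered as $s\to1/2$.

\begin{theorem}\label{T4}
Let $n\ge2$ and let $E_0\subset\R^n$ be an open set whose perimeter in unit balls is uniformly bounded. Let $u_\eps$ solve \eqref{AC} for $t>0$, with $u_\eps=\chi_{E_0}-\chi_{\R^n\setminus E_0}$ for $t\le0$.
\begin{enumerate}
\item[(i)] Condition \eqref{energy} holds with $I=(0,\infty)$, and every limit $u$ satisfies $\Sigma\cap\{t=0\}\subset\partial E_0\times\{0\}$.
\item[(ii)] If $F$ is even and $E_0=\{x_1x_2>0\}$, then the singular set has dimension $n$.
\item[(iii)] Let $E_0$ be bounded, let $s_j\uparrow1/2$, and let $\Sigma_j$ be a limit interface for $s=s_j$. Then every limit point of the sets $\Sigma_j$ in $\{t\ge0\}$ belongs to the level set flow by mean curvature of $\partial E_0$.
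\end{enumerate}
\end{theorem}

Theorem \ref{T3} should be compared with the case $s=1$. There the energy converges to a Brakke flow \cite{I1}. Layers can fold, so that the limit has higher multiplicity \cite{BS}, and Brakke's theorem \cite{Br} gives regularity almost everywhere only under a unit density hypothesis. Multiplicity one has been established for flows of closed embedded surfaces in $\R^3$ by Bamler and Kleiner \cite{BK}. For \eqref{AC} no such hypothesis is needed in any dimension.

Three observations drive the proofs. First, the stress tensor of any energy lost in the limit is positive definite when $s<1/2$. By a theorem of De Philippis and Rindler \cite{DR} it then cannot be carried by a null set. Second, the one-dimensional layer can be slid against $u_k$ without any corrector. Third, the linearization of \eqref{flow} at a plane, averaged over the angle around that plane, is the extension problem of \cite{NS} for $\mathcal H^{s+1/2}$ in $n-1$ space variables. This lets us improve flatness without first proving a Harnack inequality for the interface.

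Several ingredients are borrowed. The monotonicity formula is of the type of Struwe \cite{St}. For the Ginzburg--Landau version of \eqref{ACext} it is proved, together with the resulting clearing-out property, by Hyder, Segatti, Sire and Wang \cite{HSSW} and by Badran and Cozzi \cite{BC}. Barriers made from layers go back to \cite{ESS}, and to \cite{IS}, \cite{DSV} in nonlocal problems. Measuring flatness by translates of the extended planar solution comes from the work on the thin one-phase problem in \cite{DSR}, \cite{DSS}. The passage from $C^{1,\alpha}$ to $C^\infty$ follows the strategy of \cite{BFV} and uses the frequency localized maximum principle of \cite{WZ}. The dimension reduction is that of Federer and White \cite{Wh}.

Sections 2, 3, 4 and 5 contain, in this order, the proofs of Theorems \ref{T1}, \ref{T2}, \ref{T3} and \ref{T4}. We do not treat $s\ge1/2$, and we make no claim about uniqueness of the limit flow.

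We end by describing the closest earlier work. For solutions independent of time, parts (i) and (ii) of Theorem \ref{T1} are due to Millot, Sire and Wang \cite{MSW}, who use Marstrand's theorem. Rectifiability of their limit surfaces is proved in \cite{WWW}, and improvement of flatness for such surfaces is the subject of the very recent preprint \cite{IF}. We claim no novelty in the time-independent case. For the operator $\Hs$, the papers \cite{HSSW}, \cite{BC} and \cite{DHSW} prove small energy regularity for sphere-valued flows or their approximations. In our setting results of this kind describe the solution away from $\Sigma$. They give neither the law of motion of $\Sigma$ nor its smoothness. To our knowledge the flow \eqref{flow} has not been studied before.

\section{Proof of Theorem \ref{T1}}

We first collect the known results that we use.

\smallskip\noindent(A) Let $b>-1$ and let $V$ be a bounded weak solution of $\LL_bV=0$ in $Q_1^-$ with $y^b\partial_yV=0$ on $y=0$. Then $V$ is smooth up to $y=0$, $\partial_yV=0$ there, and $\|V\|_{C^m(Q^-_{1/2})}\le C_m\sup|V|$ for all $m$. See \cite{AFV}.

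\smallskip\noindent(B) Solutions of \eqref{AC} satisfy $|\partial_x^\alpha\partial_t^ju|\le C_{\alpha,j}\eps^{-|\alpha|-2j}$ whenever $[t-\eps^2,t]\subset I$. The functions $U$, $y^a\partial_yU$ and their $(x,t)$-derivatives are continuous up to $y=0$, and bounded for $t$ in compact subsets of $I$. This follows by iterating the Schauder estimates of \cite{ST}. They localize by (A), applied to the extension of $u-\mathcal H^{-s}(\eta\Hs u)$ with a cutoff $\eta$.

\smallskip\noindent(C) There is an increasing $\phi\in C^2(\R)$ with $(-\partial^2)^s\phi+F'(\phi)=0$ and $\phi(\pm\infty)=\pm1$. See \cite{CaS}.

\smallskip\noindent(D) Let $T$ be an $n\times n$ matrix of Radon measures on $\R^n$ whose row-wise divergence is a Radon measure. Then $\det(dT/d|T|)=0$ a.e.\ with respect to the singular part of $|T|$. See \cite{DR}.

\smallskip
We also need some direct consequences of \eqref{ext} for functions with $|u|,|\tilde u|\le1$. We have $|\nabla U|\le C/y$, and weak$^*$ convergence of the data implies smooth local convergence of the extensions in $\{y>0\}$. The kernel $e^{-y^2/(4\tau)}K(\zeta)$ is smooth, with integrable derivatives, outside any neighborhood of $\zeta=0$. Hence
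\begin{equation}\label{tail}
u\le\tilde u\ \text{ in }C_R^-(z)\quad\Longrightarrow\quad U\le\tilde U+C(y/R)^{2s}\ \text{ in }Q^-_{R/2}(z).
\end{equation}
If $u=\tilde u$ in $C_R^-(z)$, then above this cylinder
\begin{equation}\label{quot}
y^{-2s}(U-\tilde U)\text{ is a smooth solution of }\LL_{1+2s}V=0\text{ which is even in }y .
\end{equation}
In particular $|\nabla(U-\tilde U)|\le C_Ry^{2s-1}$ in $Q^-_{R/2}(z)$. Finally, suppose that the positive or the negative part of $\tau\mapsto\int u(z-\zeta)K(\zeta)\,d\xi$ is integrable. Then, by monotone convergence,
\begin{equation}\label{Klim}
\gamma_s\K[u](z)=\lim_{y\to0}y^{-2s}U(x,y,t).
\end{equation}
This applies in the definition of viscosity solutions, because there $\pm\int u(z_0-\zeta)W\,d\xi\ge-C\sqrt\tau$.

For $z_0=(x_0,t_0)$ put $X_0=(x_0,0)$, $G=\exp(-|X-X_0|^2/(4\rho^2))$ and
\[
\Phi(z_0,\rho)=\rho^{2s-n}\int G\,d\mu_{t_0-\rho^2},\qquad Z_{z_0}U=(X-X_0)\cdot\nabla U+2(t-t_0)\partial_tU .
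\]

\begin{lemma}\label{mono}
If $u$ solves \eqref{AC} and $t_0-\rho^2\in I$, then
\[
\partial_\rho\Phi(z_0,\rho)\ge\tfrac12\rho^{2s-n-3}\int y^a|Z_{z_0}U(X,t_0-\rho^2)|^2G\,dX .
\]
\end{lemma}

\begin{proof}
Let $V(X,\rho)=U(X_0+\rho X,t_0-\rho^2)$ and $g=y^ae^{-|X|^2/4}$. By \eqref{ACext}, $\dv(g\nabla V)=-\frac12g\rho V_\rho$, and $y^aV_y=\kappa(\rho/\eps)^{2s}F'(V)$ on $y=0$. Moreover
\[
\Phi=\tfrac12\int g|\nabla V|^2dX+\kappa(\rho/\eps)^{2s}\int_{y=0}F(V)e^{-|x|^2/4}dx .
\]
Differentiate and integrate by parts, as (B) allows. The boundary term cancels the derivative of $F(V)$. What remains is $\frac\rho2\int gV_\rho^2$ plus the non-negative term coming from $\rho^{2s}$. Since $\rho V_\rho=Z_{z_0}U$, the lemma follows.
\end{proof}

\subsection{Proof of (i) and (ii)}
Let $J\subset I$ be compact, and let $B^+(x,\rho)$ be the half ball in $\{y\ge0\}$ centered at $(x,0)$. By \eqref{energy} and $|\nabla U_k|\le C/y$, the mean of $\Phi_k(z,\cdot)$ over $(\rho_0,2\rho_0)$ is bounded if $\rho_0$ is small and fixed, uniformly for $t$ near $J$. Lemma \ref{mono} then bounds $\Phi_k(z,\rho)$ for $\rho\le\rho_0$. Hence, for $x\in\R^n$ and $t\in J$,
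\begin{equation}\label{growth}
\mu^k_t(B^+(x,\rho))\le M\rho^{n-2s}\ \text{ if }\rho\le\rho_0,\qquad \mu^k_t(B^+(x,\rho))\le M\rho^{n}\ \text{ if }\rho\ge\rho_0 .
\end{equation}
The lemma also bounds $Z_zU_k$, and therefore $\partial_tU_k$, in $L^2_{\rm loc}(y^adXdt)$.

Fix $\delta_0,c_0\in(0,1)$ such that $F''(v)\ge c_0$ for $1-\delta_0\le|v|\le1$. Suppose that $|u_k(z)|\le1-\delta_0$. By (B), $F(u_k)\ge c$ in $C^-_{2\lambda\eps_k}(z)$ for a small fixed $\lambda$. Thus $\Phi_k(z,\lambda\eps_k)\ge\theta_0$ for some $\theta_0=\theta_0(n,s,F)>0$, and
\begin{equation}\label{clear}
|u_k(z)|\le1-\delta_0\quad\Longrightarrow\quad\Phi_k(z,\rho)\ge\theta_0\ \text{ for }\eps_k\le\rho\le\rho_0 .
\end{equation}
Pass to a subsequence along which $u_k$ converges weakly$^*$ to $u$, the measures $\mu_t^kdt$ converge weakly to a measure $\mu$, and the sets $\{|u_k|\le1-\delta_0\}$ converge in the sense of Kuratowski to a relatively closed set $\Sigma'\subset\R^n\times I$.

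\smallskip\noindent\emph{Step 1: away from $\Sigma'$.}
Let $O$ be a ball whose closure lies in $(\R^n\times I)\setminus\Sigma'$. For large $k$ we have, say, $u_k>1-\delta_0$ in $O$. The sign does not depend on $k$, by weak convergence. Then $p=1-u_k$ satisfies $\Hs p\le-c_0\eps_k^{-2s}p$ in $O$. Take a smooth $\chi\ge0$ which vanishes on a smaller ball $O'$ and equals $2$ outside a compact subset of $O$. At a positive maximum of $p-\chi$ we have $\Hs p\ge\Hs\chi\ge-C$. Therefore $p\le C\eps_k^{2s}$ in $O'$, and $\eps_k^{-2s}F(u_k)\to0$ uniformly there.

By \eqref{tail}, $0\le1-U_k\le C(\eps_k^{2s}+y^{2s})$ above compact subsets of $O'$. Also $y^a\partial_y(1-U_k)\ge0$ on $y=0$, so $1-U_k$ satisfies the Caccioppoli inequality up to the boundary. With a cutoff at height $\delta$ it gives, above such compact sets,
\[
\limsup_{k\to\infty}\iint_{y<\delta}y^a|\nabla U_k|^2\le C\delta^{-2}\delta^{1+a}\delta^{4s}=C\delta^{2s}.
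\]
So the convergence in (ii) holds away from $\Sigma'$.

\smallskip\noindent\emph{Step 2: $\Sigma'$ is a null set.}
Let $z\in\Sigma'$. Then \eqref{clear} holds at points $z_k\to z$, and we use it for $r\le\rho\le2r$. By \eqref{growth}, the region outside $B^+(x_k,Rr)$ contributes at most $\theta_0/2$ if $R$ is large and $r$ is small. Hence $\mu$ gives mass at least $cr^{n+2-2s}$ to the parabolic ball of radius $2Rr$ around $z$, for all small $r$. By the Vitali covering lemma, $\Sigma'$ has parabolic dimension at most $n+2-2s$. So it has Lebesgue measure zero.

\smallskip\noindent\emph{Step 3: no energy is lost.}
Write $\partial_{n+1}=\partial_y$. Along a further subsequence we have, as measures,
\[
y^a\partial_iU_k\partial_jU_k\rightharpoonup y^a\partial_iU\partial_jU+\nu_{ij},\qquad\kappa\eps_k^{-2s}F(u_k)\rightharpoonup\nu_0 .
\]
The matrix $(\nu_{ij})$ is non-negative. By Step 1, all of $\nu_{ij}$ and $\nu_0$ are supported on $\Sigma'\subset\{y=0\}$. Let $\nu=\sum_{i\le n+1}\nu_{ii}$.

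Let $\eta=\varphi(x,t)\chi(y/\delta)$, where $\varphi$ and $\chi$ are smooth with compact support and $\chi=1$ near $0$. Multiply the equation for $U_k$ by $\eta y^{1+a}\partial_yU_k$ and integrate by parts. The boundary terms at height $y$ are $O(y^{2s})$ by (B). Dropping the index $k$, we find
\[
\iint y^a\eta\bigl(U_y^2-(1-s)|\nabla U|^2\bigr)=\iint y^{1+a}\Bigl(\tfrac12|\nabla U|^2\eta_y-U_y\nabla U\cdot\nabla\eta-\eta U_yU_t\Bigr).
\]
Because of the extra factor $y$, the right side converges as $k\to\infty$ to the same expression for the limit $U$. That expression tends to $0$ with $\delta$, since $y|\eta_y|\le C$. Hence $\nu_{n+1,n+1}=(1-s)\nu$. The block $(\nu_{ij})_{i,j\le n}$ therefore has trace $s\nu$, and
\begin{equation}\label{posdef}
\bigl((\tfrac12\nu+\nu_0)\delta_{ij}-\nu_{ij}\bigr)_{i,j\le n}\ \ge\ \bigl((\tfrac12-s)\nu+\nu_0\bigr)\,{\rm Id}.
\end{equation}

Next take $\delta=1$ and multiply the equation by $\eta y^a\partial_iU_k$, $i\le n$. This gives $\dv_xT^k=-g^k$, where
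\begin{align*}
T^k_{ij}&=\int y^a\bigl(\tfrac12|\nabla U_k|^2\delta_{ij}-\partial_iU_k\partial_jU_k\bigr)\chi\,dy+\kappa\eps_k^{-2s}F(u_k)\delta_{ij},\\
g^k_i&=\int y^a\partial_iU_k\,(\chi\partial_tU_k+\chi'\partial_yU_k)\,dy .
\end{align*}
Locally, the energy and $T^k$ are bounded in $L^\infty_tL^1_x$, and $g^k$ is bounded in $L^2_tL^1_x$. So $\nu_{ij}$, $\nu_0$ and the limits of $T^k$, $g^k$ disintegrate with respect to $dt$. Writing the latter as $T_tdt$ and $g_tdt$, we get $\dv T_t=-g_t$ for a.e.\ $t$. By Step 2, for a.e.\ $t$ the singular part of $T_t$ is the time slice of the left side of \eqref{posdef}. As $s<1/2$, its polar is positive definite. By (D) this singular part vanishes. Thus $\nu=\nu_0=0$, which is (ii).

\smallskip\noindent\emph{Step 4: the density.}
Define $\Phi$ for the limit with $\mu_t=\frac12y^a|\nabla U|^2dX$, and set
\[
\Psi(z,r)=\int_1^2\Phi(z,\lambda r)\,d\lambda .
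\]
By (ii) and \eqref{growth}, $\Psi_k(z_k,r)\to\Psi(z,r)$ when $z_k\to z$. So $\Psi(z,\cdot)$ is non-decreasing, and $\Theta(z)=\lim_{r\to0}\Psi(z,r)$ exists. By Fatou's lemma, the integrated form of Lemma \ref{mono} passes to the limit as well.

By \eqref{clear}, $\Theta\ge\theta_0$ on $\Sigma'$. If $u$ is a.e.\ constant in some $C_r^-(z)$, then $|\nabla U|\le Cy^{2s-1}$ in $Q^-_{r/2}(z)$ by \eqref{quot}. Hence $\Phi(z,\rho)=O(\rho^{4s})$, $\Theta(z)=0$ and $z\notin\Sigma'$. With Step 1 this shows that $\Sigma'=\Sigma$ in $\R^n\times I$, that
\begin{equation}\label{gap}
\Theta\ge\theta_0\ \text{ on }\Sigma,\qquad\Theta=0\ \text{ off }\Sigma,
\end{equation}
and that
\begin{equation}\label{back}
u=\pm1\text{ a.e.\ in some }C_r^-(z)\quad\Longrightarrow\quad z\in E^\pm .
\end{equation}
Since $\Sigma$ is null, every $C_r^-(z)$ with $z\in\Sigma$ meets both $E^+$ and $E^-$. This proves (i).

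\subsection{Proof of (iii)}
By symmetry we consider the plus sign. Let $z_0\in\Sigma$ and $\varphi$ be as in the definition, and suppose that $\K[u](z_0)>4\eta$ for some $\eta>0$. Let $d(\cdot,t)$ be the signed distance to the boundary of $\{\varphi(\cdot,t)>|x-x_0|^2+|t-t_0|^2\}$, positive inside. Choose $R$ so small that $d$ is smooth on $C_{4R}^-(z_0)$ and that $Q=\overline{C_R^-(z_0)}$ satisfies
\begin{equation}\label{inside}
(Q\cap\{d\ge0\})\setminus\{z_0\}\subset E^+ .
\end{equation}
This is possible by \eqref{back}. For $\beta\in\R$ and $z_1\in C^-_{R/2}(z_0)$ put $e=\nabla_xd(z_1)$ and
\[
v=\phi\Bigl(\frac{d+\beta}{\eps_k}\Bigr),\qquad\ell=\phi\Bigl(\frac{d(z_1)+\beta+e\cdot(x-x_1)}{\eps_k}\Bigr).
\]
Then $\ell(z_1)=v(z_1)$, and $\ell$ is an exact solution of \eqref{AC} by (C).

Let $N=\{\tau\le\delta,\ |\xi|\le R/2\}$ with $\delta\le R^2/4$, and write $\xi=\xi^\perp+\lambda e$. The gradient of $d$ is constant along normal lines. Hence, on $N$,
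\[
|d(z_1-\zeta)-d(z_1)+\lambda|\le m:=C(|\xi^\perp|^2+\tau).
\]
Since $\phi$ is increasing with total variation $2$, the integral of $|v-\ell|(z_1-\zeta)$ with respect to $\lambda$ is at most $4m$. So its integral against $W\,d\xi$ is at most $C\sqrt\tau$, and
\begin{equation}\label{near}
\int_N|v-\ell|(z_1-\zeta)K\,d\zeta+2\int_{\tau\le\delta,\,|\xi|>R/2}K\,d\zeta\le C\delta^{1/2-s},
\end{equation}
uniformly in $k$, $\beta$ and $z_1$. Fix $\delta$ so that the right side is at most $\eta$ and $\int_{\tau>\delta}u(z_0-\zeta)K>4\eta$.

The kernel $K\chi_{\{\tau>\delta\}}$ is integrable. Its convolution with $u_k$ thus converges locally uniformly to its convolution with $u$, which is continuous. The kernel is also even in $\xi$, so its convolution with $\ell$ at $z_1$ is $O(|d(z_1)|+|\beta|)+o(1)$ as $k\to\infty$. Hence there is $r<R/2$ such that, for large $k$,
\begin{equation}\label{far}
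\int_{\tau>\delta}(u_k-\ell)(z_1-\zeta)K\,d\zeta\ge3\eta\qquad\text{if }z_1\in C_r^-(z_0),\ |\beta|\le r .
\end{equation}
Let $p$ be a positive multiple of the Euclidean distance to $C^-_{r/2}(z_0)$, so small that $\int_N|p(z_1)-p(z_1-\zeta)|K\le\eta$ for all $z_1$. By \eqref{inside} and (i), there are $\beta_0\in(0,r)$ and $\omega_k\to0$ such that the alternative
\begin{equation}\label{alt}
u_k\ge1-\omega_k\qquad\text{or}\qquad v\le-1+\omega_k
\end{equation}
holds at each point of $Q\setminus C^-_{r/2}(z_0)$ if $|\beta|\le\beta_0$, and at each point of $Q$ if $\beta=-\beta_0$.

Fix a large $k$, and let $M(\beta)=\max_Q(v-p-u_k)$ for $|\beta|\le\beta_0$. Suppose that $M(\beta)\ge0$ and that the maximum is attained at $z_1$. Since \eqref{alt} implies $v-u_k\le\omega_k$, we have $z_1\in C_r^-(z_0)$. Also $(\ell-u_k)(z_1)\ge0$, and for $\zeta\in N$ maximality gives
\[
(\ell-u_k)(z_1)-(\ell-u_k)(z_1-\zeta)\ge p(z_1)-p(z_1-\zeta)+(v-\ell)(z_1-\zeta).
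\]
With \eqref{near} and \eqref{far} we get $|\Gamma(-s)|\,\Hs(\ell-u_k)(z_1)\ge3\eta-\eta-\eta>0$. Both $\ell$ and $u_k$ solve \eqref{AC}. Therefore
\begin{equation}\label{contact}
F'(u_k(z_1))>F'(v(z_1)),\qquad\text{while}\qquad u_k(z_1)\le v(z_1).
\end{equation}
If \eqref{alt} held at $z_1$, both values would lie in one interval on which $F'$ increases, contrary to \eqref{contact}. So \eqref{alt} fails at $z_1$. Hence $\beta\ne-\beta_0$ and $p(z_1)=0$, and then $M(\beta)=v(z_1)-u_k(z_1)\neq0$ by \eqref{contact}.

We have shown that $M(-\beta_0)<0$ and that the continuous function $M$ has no zero. Thus $M(\beta_0)<0$ for all large $k$. It follows that $u=1$ a.e.\ in a backward cylinder at $z_0$. By \eqref{back} this contradicts $z_0\in\Sigma$. \qed

\section{Proof of Theorem \ref{T2}}

Note that \eqref{back} holds for every viscosity solution, since its hypothesis gives $\pm\K[u](z)=\infty$. Let $P(x_n,y)$ be the extension of $\sgn x_n$. In this section $r=(x_n^2+y^2)^{1/2}$, and we call $\{r=0\}$ the edge. For $y>0$, $P(\cdot,y)$ is an odd increasing bijection from $\R$ onto $(-1,1)$, and
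\[
h:=\partial_nP=c\,y^{2s}r^{-1-2s},\qquad c>0.
\]
Since $|\partial_n\log h|\le2/r$,
\begin{equation}\label{shift}
P(x_n+\lambda,y)=P+\lambda h\,\bigl(1+O(|\lambda|/r)\bigr)\qquad\text{for }|\lambda|\le r/2 .
\end{equation}
We say that $u$ is \emph{$\sigma$-flat} in $Q_\rho^-(z_0)$, in the direction of the unit vector $e$, if
\[
P\bigl((x-x_0)\cdot e-\sigma\rho,y\bigr)\le U\le P\bigl((x-x_0)\cdot e+\sigma\rho,y\bigr)\quad\text{in }Q_\rho^-(z_0).
\]
Letting $y\to0$, we then have $u=\pm1$ a.e.\ in the part of $C_\rho^-(z_0)$ where $\pm(x-x_0)\cdot e>\sigma\rho$. Theorem \ref{T2} will be deduced from the following local statement about the extension.

\begin{theorem}\label{improve}
Let $0<\alpha<1$. There are $\rho,\bar\sigma\in(0,1)$ and $C$, depending only on $n,s,\alpha$, with the following property. Let $u$ be a viscosity solution in an open set containing $C_1^-$, with $0\in\Sigma$. If $u$ is $\sigma$-flat in $Q_1^-$ in the direction $e_n$, and $0<\sigma\le\bar\sigma$, then $u$ is $\sigma\rho^\alpha$-flat in $Q_\rho^-$ in a direction $e$ with $|e-e_n|\le C\sigma$.
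\end{theorem}

\begin{proof}
Consider a sequence of such solutions $u_k$ with $\sigma_k\to0$. It suffices to prove the conclusion for infinitely many $k$, with $\rho$ and $C$ independent of the sequence. Define $w_k$ in $Q_1^-$ by
\[
U_k=P(x_n+\sigma_kw_k,y),\qquad |w_k|\le1 .
\]
Let $\mathcal Q$ be $Q_1^-$ together with its base $C_1^-\times\{y=0\}$.

\smallskip\noindent\emph{Step 1: away from the edge.}
By \eqref{shift}, $(U_k-P)/(\sigma_kh)=w_k+O(\sigma_k/r)$ where $r\ge2\sigma_k$. By \eqref{quot} and (A), a subsequence of $(U_k-P)/(\sigma_ky^{2s})$ converges smoothly on compact subsets of $\mathcal Q\setminus\{r=0\}$. So $w_k$ converges uniformly on such sets to a smooth function $w$, even in $y$, with $|w|\le1$ and $\LL_a(hw)=0$. Being even, $w$ is a smooth function of $x'$, $t$, $r>0$ and $\omega=x_n/r\in[-1,1]$. Using $\LL_ah=0$ we compute
\begin{equation}\label{lin}
w_t=\Delta_{x'}w+w_{rr}-\frac{2s}rw_r+\frac1{r^2}\Bigl((1-\omega^2)w_{\omega\omega}-(2+2s)\omega w_\omega\Bigr).
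\end{equation}
Let $w^*$ and $w_*$ be the upper and lower half-relaxed limits of $w_k$ on $\mathcal Q$. That is, $w^*$ at a point is the largest upper limit of $w_k$ along sequences converging to that point, and similarly for $w_*$. Both equal $w$ away from the edge.

\smallskip\noindent\emph{Step 2: the angular dependence.}
Let $\mathcal D=\{(x',r,t):|x'|<1/2,\ 0\le r<1/2,\ -1/4<t\le0\}$. Let $\bar w(x',r,t)$ be the mean of $w$ with respect to $(1-\omega^2)^sd\omega$. The last term of \eqref{lin} has mean zero, so
\begin{equation}\label{bessel}
\bar w_t=\Delta_{x'}\bar w+\bar w_{rr}-\frac{2s}r\bar w_r\qquad\text{for }r>0 .
\end{equation}
We claim that
\begin{equation}\label{angle}
|w-\bar w|\le Cr^2\qquad\text{on }\overline{\mathcal D}\cap\{r>0\}.
\end{equation}
The function $g=w_\omega$ is bounded up to the edge, by the estimates of Step 1 rescaled to cylinders of size comparable to $r$. It solves
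\[
g_t=\Delta_{x'}g+g_{rr}-\frac{2s}rg_r+\frac1{r^2}\Bigl((1-\omega^2)g_{\omega\omega}-(4+2s)\omega g_\omega-(2+2s)g\Bigr).
\]
The drift points inward at $\omega=\pm1$, so the maximum principle needs no condition there. The function $1/r$ is a solution. For $t\le t_0$ the function
\[
B=r^2+\frac sn\bigl(|x'-x_0'|^2+t_0-t\bigr)
\]
is a supersolution, since $-2s-(2-4s)+(2+2s)>0$. Thus $|g|\le CB+\lambda/r$ in a backward cylinder of fixed size at $(x_0',0,t_0)$, for every $\lambda>0$. Letting $\lambda\to0$ and evaluating at $(x_0',t_0)$ gives $|g|\le Cr^2$, and \eqref{angle} follows.

\smallskip\noindent\emph{Step 3: the condition on the edge.}
Let $\psi(x',t)$ be smooth and let $\lambda>0$. We claim that $w^*-\psi+\lambda r^{1+2s}$ has no local maximum, relative to $\mathcal Q$, on the edge.

Suppose that it has one at the edge point $(x_0',t_0)$, with value $0$. Add $|x'-x_0'|^2+|t-t_0|^2$ to $\psi$, and cut $\psi$ off far away. Let $d(\cdot,t)$ be the signed distance in $\R^n$ to the graph $x_n=-\sigma_k\psi$, positive above. On bounded sets,
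\[
d=x_n+\sigma_k\psi+O(\sigma_k^2),\qquad|\partial_td-\Delta d|\le C_1\sigma_k .
\]
Put
\[
\chi(r)=-\frac\lambda2r^{1+2s}-\frac{C_1}ar^2,\qquad Y=P+\sigma_kh\chi,\qquad V(X,t)=Y(d(x,t),y).
\]
By \eqref{lin}, $\LL_aY=-\sigma_kh(\chi''-2s\chi'/r)=2C_1\sigma_kh$. Also $|\partial_nY|\le2h$ for large $k$. Since $|\nabla_xd|=1$,
\[
\LL_aV=(\partial_td-\Delta d)\,\partial_nY(d,y)+2C_1\sigma_kh(d,y)\ge0 .
\]
For $|\beta|\le1$ let $V^\beta$ and $d^\beta$ be $V$ and $d$ evaluated at $x+\sigma_k\beta e_n$. As $|\chi|\le Cr$, \eqref{shift} gives
\begin{equation}\label{Vbeta}
V^\beta=P\bigl(x_n+\sigma_k(\psi+\chi(r)+\beta)+O(\sigma_k^2),\,y\bigr).
\end{equation}

Since $r^2=o(r^{1+2s})$, the function $w^*-\psi-\chi$ has a strict maximum, equal to $0$, in a small closed box $N$ which is a neighborhood of our point relative to $\mathcal Q$. Let $\partial N$ be its boundary relative to $\mathcal Q$. Let $\beta_k$ be the smallest $\beta\in[-1,1]$ such that $U_k\le V^\beta$ in $N\cap\{y>0\}$. By \eqref{Vbeta}, $\beta_k\to0$ along a subsequence. Moreover there is $\eta>0$ such that, for large $k$,
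\begin{equation}\label{margin}
U_k\le V^\beta\ \text{ in a fixed neighborhood of }\partial N,\qquad\text{for all }\beta\in[-\eta,1].
\end{equation}

We show that $u_k=-1$ a.e.\ near each point $z_1$ of the compact set $\{d^{\beta_k}\le0\}\cap N\cap\{y=0\}$, relative to $N$. If $d^{\beta_k}(z_1)<0$, this follows from $U_k\le V^{\beta_k}$. If $z_1\in\partial N$, it follows from \eqref{margin} with $\beta=-\eta$. In the remaining case $d^{\beta_k}(z_1)=0$, and $u_k=-1$ a.e.\ on $\{d^{\beta_k}<0\}$ in a backward cylinder at $z_1$. Furthermore
\[
U_k(x_1,y,t_1)\le Y(0,y)=c\sigma_k\chi(y)/y\le-\tfrac12c\lambda\sigma_ky^{2s}.
\]
By \eqref{Klim}, $\K[u_k](z_1)<0$. Since $u_k$ is a viscosity solution, $z_1\notin\Sigma$, and so $z_1\in E^-$.

By compactness the same property holds for the set $\{d^\beta\le0\}$, for some $\beta\in(-\eta,\beta_k)$. Consider a point of $N\setminus\partial N$ with $y=0$. Either $d^\beta\le0$ and $U_k\to-1$ there, or $d^\beta>0$ and $V^\beta\to1$ there. In both cases $\limsup(U_k-V^\beta)\le0$. By \eqref{margin} and the maximum principle, $U_k\le V^\beta$ in $N$. This contradicts the choice of $\beta_k$ and proves the claim. Symmetrically, $w_*-\psi-\lambda r^{1+2s}$ has no local minimum on the edge.

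\smallskip\noindent\emph{Step 4: the two limits agree.}
Define $f^*$ on $\overline{\mathcal D}$ as $\bar w$ for $r>0$ and as $w^*$ for $r=0$, and define $f_*$ likewise. By \eqref{angle} they are upper and lower semicontinuous. Given a continuous function $g$ on $\partial_p\mathcal D=\overline{\mathcal D}\setminus\mathcal D$, let $f_g\in C(\overline{\mathcal D})$ solve \eqref{bessel} with boundary values $g$ and with $r^{-2s}\partial_rf_g=0$ on $r=0$. After even reflection this is the continuous Dirichlet problem for an $A_2$-weighted operator in a Lipschitz cylinder, see \cite[Section 3]{NS}. By (A), $f_g$ is smooth in $\mathcal D$ and $f_g=f_g(x',0,t)+O(r^2)$.

Assume that $g\ge f^*$ on $\partial_p\mathcal D$, and consider $f^*-f_g+\lambda(r^{1+2s}-t)$ with $\lambda>0$. It is a strict subsolution of \eqref{bessel}, so it has no maximum in $\mathcal D\cap\{r>0\}$. By \eqref{angle}, a maximum in $\mathcal D\cap\{r=0\}$ would be a local maximum of $w^*-f_g(x',0,t)-\lambda t+\frac\lambda2r^{1+2s}$. Step 3 excludes this. Letting $\lambda\to0$ we get $f^*\le f_g$. In the same way $f_*\ge f_g$ if $g\le f_*$.

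The parabolic measure of this problem does not charge $\partial_p\mathcal D\cap\{r=0\}$. Indeed, it is the exit distribution of a Brownian motion in $x'$ and an independent reflecting Bessel process in $r$. An exit with $r=0$ occurs at a time determined by the Brownian motion alone, and the Bessel process is almost surely non-zero at any given positive time. So $f^*=f_*$ a.e.\ with respect to parabolic measure. Approximating $f^*$ and $f_*$ monotonically by continuous data, we conclude that $f^*=f_*=:f$ in $\mathcal D$, and that $f$ is a limit of solutions $f_g$ with $|g|\le1$.

\smallskip\noindent\emph{Step 5: conclusion.}
Now $w^*=w_*$ near the origin, so $w_k\to w$ uniformly there, up to the edge. By (A) and \eqref{angle} there is $\xi\in\R^{n-1}$, $|\xi|\le C$, with $|w-f(0)-\xi\cdot x'|\le C\rho^2$ in $Q_\rho^-$ for $\rho\le1/8$. If $f(0)\ne0$, then $u_k$ would be a.e.\ constant in a backward cylinder at $0\in\Sigma$, contrary to \eqref{back}. So $f(0)=0$. Choose $\rho$ with $2C\rho^2\le\rho^{1+\alpha}$, and let $e$ be the normalization of $(\sigma_k\xi,1)$. Since $e=(\sigma_k\xi,1)+O(\sigma_k^2)$, the conclusion holds for large $k$.
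\end{proof}

\subsection{The interface is a $C^{1,\alpha}$ graph}
Let $u$ be as in Theorem \ref{T2}, fix $\alpha\in(2s,1)$, and put $\rho_1=\sqrt{\sigma_0}$. Let $z_0\in\Sigma\cap C^-_{3/4}$ with $t_0<0$. By \eqref{tail},
\[
P(x_n-\sigma_0,y)-Cy^{2s}\le U\le P(x_n+\sigma_0,y)+Cy^{2s}\quad\text{in }Q^-_{\rho_1}(z_0).
\]
Since $h\ge cy^{2s}\rho_1^{-1-2s}$ for $r\le5\rho_1$, the terms $Cy^{2s}$ are absorbed by a shift of size $C\rho_1^{1+2s}$. So $u$ is $\sigma$-flat in $Q^-_{\rho_1}(z_0)$ with $\sigma=C\rho_1^{2s}$. If $\sigma_0$ is small we can iterate Theorem \ref{improve}. We obtain a direction $e(z_0)$, with $|e(z_0)-e_n|\le C\sigma$, in which $u$ is $C\sigma(\rho/\rho_1)^\alpha$-flat in $Q_\rho^-(z_0)$ for all $\rho\le\rho_1$.

Each line in the direction $e_n$ joins $E^-$ to $E^+$, so it meets $\Sigma$. By the flatness and \eqref{back} it does so only once. Thus $\Sigma$ is a graph $x_n=\psi(x',t)$ which separates $E^-$ from $E^+$. At each point $(x_0',t_0)$, and for $t\le t_0$, the function $\psi$ differs from an affine function of $x'$ by at most $C(|x'-x_0'|+|t-t_0|^{1/2})^{1+\alpha}$. Comparing these expansions at two points, in a cylinder lying in the past of both, we see that $\psi$ belongs to the parabolic H\"older class of order $1+\alpha$.

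The flatness also gives $|\int u(z_0-\zeta)W\,d\xi|\le C\tau^{\alpha/2}$ and $|U(x_0,y,t_0)|\le P(Cy^{1+\alpha},y)\le Cy^\alpha$. As $\alpha>2s$, \eqref{Klim} applies and yields $\K[u](z_0)=0$.

\subsection{The graph is smooth}
In this subsection $z=(x',t)$ and $\zeta=(\xi,\tau)$ lie in $\R^{n-1}\times\R$, and $W$ is the heat kernel of $\R^{n-1}$. We put $|\zeta|=|\xi|+\sqrt\tau$ and $\zeta^*=(-\xi,\tau)$. Let $S_j$, $j\ge0$, be Littlewood--Paley projections adapted to parabolic dilations, with real even symbols. For $\gamma>0$ let $\mathcal C^\gamma$ be the space with norm $\|f\|_\gamma=\sup_j2^{j\gamma}\|S_jf\|_\infty$. It is the parabolic H\"older space if $\gamma$ is not an integer. It is an algebra, and it is stable under composition with smooth functions. Put
\[
D_\zeta f=f-f(\cdot-\zeta),\qquad\delta_\zeta=D_\zeta+D_{\zeta^*}.
\]
By Bernstein's inequality,
\begin{equation}\label{bern}
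\|D_\zeta S_jf\|_\infty\le C\min(1,2^j|\zeta|)\|S_jf\|_\infty,\quad\|\delta_\zeta S_jf\|_\infty\le C\min(1,2^j|\zeta|)^2\|S_jf\|_\infty .
\end{equation}

It suffices to show that if $\psi$ is locally in $\mathcal C^\gamma$ with $\gamma>1+2s$, then it is locally in $\mathcal C^{\gamma+2s}$. Fix a point. Replace $\psi$ by a compactly supported function in $\mathcal C^\gamma$ which agrees with it near that point, and replace $u$ by $\sgn(x_n-\psi)$. Near the point this changes $\K[u]$ by a smooth function of $(x,t)$. So now $\K[u](x',\psi,t)$ is in $\mathcal C^\gamma$ near the point.

Integrating in $\xi_n$ we find that $\K[u](x',\psi,t)=\int\erf(q_\zeta)\tau^{-1-s}W\,d\zeta$, where $q_\zeta=D_\zeta\psi/(2\sqrt\tau)$. Symmetrizing in $\xi$ shows that this equals $\frac14L\psi$, where
\begin{gather*}
Lf(z)=\int\delta_\zeta f(z)\,A_\zeta(z)\,K'(\zeta)\,d\zeta,\qquad K'=\tau^{-3/2-s}W,\\
A_\zeta=\int_0^1\erf'\bigl(\theta q_\zeta-(1-\theta)q_{\zeta^*}\bigr)d\theta .
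\end{gather*}
Put $\beta=\gamma-1$ and fix $\alpha$ with $2s<\alpha<\min(1,\beta)$. By \eqref{bern}, $\|q_\zeta\|_\beta\le C|\zeta|/\sqrt\tau$. Hence $A_\zeta>0$, $A_\zeta\ge c$ for $|\xi|\le\sqrt\tau$, and $\|A_\zeta\|_\beta\le C(|\zeta|/\sqrt\tau)^m$ for some $m$. In particular
\begin{equation}\label{moment}
\int\min(1,|\zeta|^{1+\alpha})\,\|A_\zeta\|_\beta\,K'(\zeta)\,d\zeta<\infty .
\end{equation}
Let $\varphi=\eta\psi$, where $\eta$ is a cutoff supported close to our point. Then
\[
\delta_\zeta\varphi=\eta\,\delta_\zeta\psi+\psi\,\delta_\zeta\eta-D_\zeta\eta\,D_\zeta\psi-D_{\zeta^*}\eta\,D_{\zeta^*}\psi .
\]
The last three terms have norm at most $C\min(1,|\zeta|^2)$ in $\mathcal C^\beta$. So $L\varphi\in\mathcal C^\beta$.

Next we use the commutator estimate
\[
\|S_j(Av)-AS_jv\|_\infty\le C2^{-j\beta}\|A\|_\beta\|v\|_{\beta-\alpha}.
\]
To see it, split $A$ at a frequency which is a small multiple of $2^j$. The high part is bounded by $C2^{-j\beta}\|A\|_\beta$. For the low part only frequencies of $v$ comparable to $2^j$ matter, and the commutator is bounded by $C2^{-j\alpha}\|A\|_\alpha2^{-j(\beta-\alpha)}\|v\|_{\beta-\alpha}$. We apply the estimate to $v=\delta_\zeta\varphi$, for which $\|v\|_{\beta-\alpha}\le C\min(1,|\zeta|^{1+\alpha})$ by \eqref{bern}. With \eqref{moment} we obtain
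\begin{equation}\label{LS}
\|LS_j\varphi\|_\infty\le C2^{-j\beta}.
\end{equation}

For $j\ge1$, the modulus of $g=S_j\varphi$ attains its maximum at some point $z$, and we may assume that $g(z)\ge0$. Then $\delta_\zeta g(z)\ge0$ for all $\zeta$, and
\[
Lg(z)\ge c\int_{|\xi|\le\sqrt\tau}\delta_\zeta g(z)K'(\zeta)\,d\zeta\ge c\,2^{j(1+2s)}\|g\|_\infty .
\]
The last inequality follows by scaling and compactness. If it failed, normalized rescalings would converge to a bounded function with spectrum in a fixed annulus, equal to $1$ on an open set. Such a function is real analytic, hence constant, which its spectrum forbids. Together with \eqref{LS} this gives $\varphi\in\mathcal C^{\beta+1+2s}=\mathcal C^{\gamma+2s}$. Theorem \ref{T2} is proved. \qed

\section{Proof of Theorem \ref{T3}}

Let $z_0\in\Sigma$, let $r_j\to0$, and put $u^j(x,t)=u(x_0+r_jx,t_0+r_j^2t)$. The same rescaling turns $u_k$ into a solution of \eqref{AC} with parameter $\eps_k/r_j$, and it preserves the first bound in \eqref{growth}, now for $\rho\le\rho_0/r_j$. Choose $k=k_j$ so large that $\eps_k/r_j\le1/j$ and that, on the ball of radius $j$, the rescaled $u_k$ and $\nabla U_k$ are within $1/j$ of $u^j$ and $\nabla U^j$ in $L^1$ and $L^2(y^adXdt)$.

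Section 2 applies to this diagonal sequence on every bounded time interval. So a subsequence of $u^j$ converges, with strong convergence of $\nabla U^j$, to a function $u^\infty$, which we call a tangent flow. It satisfies \eqref{gap} and \eqref{back} in $\R^{n+1}$, and
\begin{equation}\label{growth2}
\mu_t^\infty(B^+(x,\rho))\le M\rho^{n-2s}\qquad\text{for all }x,t,\rho .
\end{equation}
Moreover $\Psi^j(z_j,r)\to\Psi^\infty(z,r)$ when $z_j\to z$. By monotonicity,
\begin{equation}\label{usc}
\limsup_{j\to\infty}\Theta^j(z_j)\le\Theta^\infty(z).
\end{equation}
Also $\Psi^\infty(0,r)=\Theta(z_0)$ for all $r$. By Lemma \ref{mono}, $Z_0U^\infty=0$ for $t<0$. That is, $U^\infty$ is invariant there under parabolic dilations.

\begin{lemma}\label{plane}
If some tangent flow at $z_0$ equals $\sgn(x\cdot e)$ for $t<0$, then $z_0$ is regular and $\K[u](z_0)=0$.
\end{lemma}

\begin{proof}
By \eqref{back} and compactness there is $\tau_0\in(0,1/4)$ such that the sets
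\[
\{|x|\le1,\ \pm x\cdot e\ge\sigma_0,\ -1\le t\le\tau_0\}
\]
lie in $E^\pm(u^\infty)$. By \eqref{gap} and \eqref{usc} they do not meet $\Sigma(u^j)$ for large $j$. They are connected and $u^j\to u^\infty$, so they lie in $E^\pm(u^j)$. Now apply Theorem \ref{T2} to $u^j$ in $B(0,1)\times(\tau_0-1,\tau_0)$.
\end{proof}

The hypothesis of the lemma holds at every regular point, so \eqref{flow} holds there. The singular set $\mathcal S$ is relatively closed by definition. It remains to bound its dimension.

Let $\mathcal P^d$ and $\mathcal P^d_\infty$ denote parabolic Hausdorff measure and content, and let $\mathcal B_r(z)$ be the closed parabolic ball. Suppose that $\mathcal P^d(\mathcal S)>0$ for some $d>n$. Put $\mathcal S_q=\mathcal S\cap\{\Theta\ge q\}$. By the density theorem \cite[2.10.19]{Fe},
\[
\limsup_{r\to0}r^{-d}\mathcal P^d_\infty(\mathcal S_q\cap\mathcal B_r(z))\ge c(d)>0\qquad\text{for }\mathcal P^d\text{-a.e.\ }z\in\mathcal S_q .
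\]
Hence there is $z_0\in\mathcal S$ at which this holds for all rational $q<\Theta(z_0)$. Choose $q_j\uparrow\Theta(z_0)$ and $r_j\to0$ such that the ratio is at least $c(d)/2$, and take a tangent flow along $r_j$. By \eqref{usc}, all limit points of the rescaled sets $\mathcal S_{q_j}$ belong to
\[
\mathcal A=\{z:\Theta^\infty(z)\ge\Theta(z_0)\}.
\]
Any open cover of $\mathcal A$ covers the parts of these sets in $\mathcal B_1(0)$ for large $j$. Therefore $\mathcal P^d(\mathcal A)>0$.

Let $z_1=(x_1,t_1)\in\mathcal A$. By \eqref{growth2} and scaling, $\Psi^\infty(z_1,r)-\Psi^\infty(0,r)\to0$ as $r\to\infty$. So the non-decreasing function $\Psi^\infty(z_1,\cdot)$ is at least $\Theta(z_0)$ and tends to $\Theta(z_0)$. It is therefore constant, and $Z_{z_1}U^\infty=0$ for $t<t_1$. Subtracting this from $Z_0U^\infty=0$ we get
\[
x_1\cdot\nabla_xU^\infty+2t_1\partial_tU^\infty=0\qquad\text{for }t<\min(0,t_1).
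\]
The two terms are homogeneous of degrees $-1$ and $-2$. Hence each of them vanishes, and by homogeneity it does so for all $t<0$.

Since $d>n$, the set $\mathcal A$ is not contained in $\{t=0\}$. Nor is it contained in $V\times\R$ for a subspace $V$ of dimension $n-2$. It follows that for $t<0$ the function $u^\infty$ depends only on $x\cdot e$, for some unit vector $e$. It is homogeneous of degree zero and takes the values $\pm1$. It is not constant, because $\Theta^\infty(0)\ge\theta_0$. So $u^\infty=\pm\sgn(x\cdot e)$ for $t<0$. By Lemma \ref{plane} this contradicts $z_0\in\mathcal S$. \qed

\section{Proof of Theorem \ref{T4}}

Let $g(X)$ be the extension of $\chi_{E_0}-\chi_{\R^n\setminus E_0}$. Bounded functions of bounded variation belong locally to the Sobolev space of order $s<1/2$. So $g$ has uniformly bounded energy in unit half balls.

Problem \eqref{ACext} with initial value $g$ is the gradient flow in $L^2(y^adX)$ of a semiconvex energy. For bounded $E_0$ the standard theory gives a solution with values in $[-1,1]$ which is continuous in the energy norm up to $t=0$, compare \cite[Section 2]{HSSW}. For general $E_0$ one takes the limit of the solutions for $E_0\cap B(0,R)$. The difference $v$ of two bounded solutions satisfies a Volterra equation $v=\mathcal H^{-s}(bv)$ with bounded $b$, so the solution is unique. The potential energy vanishes initially. Hence Lemma \ref{mono} gives, for $0<\rho<\sqrt t$ and all $\eps$,
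\begin{equation}\label{initial}
\Phi_\eps((x,t),\rho)\le\tfrac12t^{s-n/2}\int y^a|\nabla g(\tilde X)|^2e^{-|\tilde X-(x,0)|^2/(4t)}\,d\tilde X .
\end{equation}

\subsection{Proof of (i) and (ii)}
By \eqref{initial}, the energy in unit half balls is uniformly bounded on bounded time intervals. This gives \eqref{energy}. Let $x_0\notin\partial E_0$. Then $|\nabla g|\le Cy^{2s-1}$ near $(x_0,0)$ by \eqref{quot}, so the right side of \eqref{initial} tends to $0$ as $(x,t)\to(x_0,0)$. By \eqref{gap}, $u$ is a.e.\ constant in $B(x_0,r)\times(0,r^2)$ for some $r$. As $t\to0$, $U(\cdot,t)\to g$ in $\{y>0\}$ with locally bounded energy, so the traces converge in $L^2_{\rm loc}$. The constant is therefore the initial value at $x_0$, and $(x_0,0)\notin\Sigma$. This proves (i).

In case (ii), uniqueness shows that $u_\eps$ is odd in $x_1$ and in $x_2$. So is $u$, and thus $\Sigma\supset\{x_1x_2=0\}$. All points of $\{x_1=x_2=0,\ t>0\}$ are then singular, and this set has parabolic dimension $n$.

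\subsection{Proof of (iii)}
We use the following characterization, see \cite[Section 10]{I2}. The level set flow of $\partial E_0$ is the largest closed set $Z\subset\R^n\times[0,\infty)$ with $Z\cap\{t=0\}\subset\partial E_0\times\{0\}$ which has the avoidance property. This means that a smooth, compact, connected mean curvature flow $M_t$, $0\le t_1\le t\le t_2$, which misses $Z$ at time $t_1$, misses it at all later times.

Let $M_t$ be such a flow. Assume that for all large $j$ the set $\Sigma_j$ misses a fixed neighborhood of $M_{t_1}\times\{t_1\}$ in $\{t\le t_1\}$. We claim that then $\dist(M_t,\{x:(x,t)\in\Sigma_j\})\ge c>0$ for $t_1\le t\le t_2$ and all large $j$.

Let $d(\cdot,t)$ be the signed distance to $M_t$. Near $M_t$ we have $|\partial_td-\Delta d|\le C_2|d|$. Extend $d$ smoothly to slightly earlier times, and put
\[
\varphi=\delta e^{-(C_2+1)(t-t_1)}-|d|.
\]
For small $\delta$ and $\tau_0$, and large $j$, the set $\{\varphi\ge0,\ t_1-\tau_0\le t\le t_1\}$ misses $\Sigma_j$. On $\{\varphi=0,\ t_1\le t\le t_2\}$ we have $\Delta\varphi-\partial_t\varphi\ge|d|\ge c>0$.

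Suppose that $\Sigma_j$ meets $\{\varphi\ge0\}$ at a first time $t_0\in(t_1,t_2]$, in a point $z_0$. The corresponding limit $u$ is a.e.\ constant, say equal to $1$, on the connected set $\{\varphi>0,\ t_1-\tau_0<t<t_0\}$. By \eqref{back}, $\varphi(z_0)=0$. Write $\{\varphi=0\}$ near $z_0$ as a graph over its tangent plane, and integrate first in the normal direction. Since $|\nabla_x\varphi|=1$, Taylor's formula gives, for $\tau<\tau_0$,
\begin{equation}\label{taylor}
\int\sgn\varphi(z_0-\zeta)\,W(\xi,\tau)\,d\xi=\sqrt{\tau/\pi}\,(\Delta\varphi-\partial_t\varphi)(z_0)+O(\tau).
\end{equation}
As $u\ge\sgn\varphi$ for these times, we obtain
\[
\K[u](z_0)\ge c\int_0^{\tau_0}\tau^{-1/2-s_j}\,d\tau-C,
\]
with $c$ and $C$ independent of $j$. The right side tends to infinity as $s_j\uparrow1/2$. For large $j$ this contradicts Theorem \ref{T1}(iii), and the claim follows.

Let $Z$ be the set of limit points of $\Sigma_j$ in $\{t\ge0\}$. Applying the claim to flows continued slightly beyond $t_2$, we see that $Z$ has the avoidance property. If $x\notin\partial E_0$, then by (i) the claim applies with $t_1=0$ to a small sphere through $x$, and so $(x,0)\notin Z$. Hence $Z$ is contained in the level set flow of $\partial E_0$. \qed

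\end{document}
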